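\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\bP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}\newcommand{\cB}{\mathcal B}
\newcommand{\bu}{\mathbf u}\newcommand{\bx}{\mathbf x}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}
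\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}\newcommand{\fP}{\mathfrak P}\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Eff}{Eff}\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}

\title{On the Batyrev--Manin conjecture for Ch\^atelet surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Batyrev--Manin conjecture, with the predicted constant, for every big line bundle on every Ch\^atelet surface over a number field. For nef and big line bundles, the defining polynomial may have any degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a number field $k$, a quadratic extension $K=k(\sqrt{-\Delta})$, and a nonconstant separable polynomial $f\in k[z]$. Homogenize $f$ to a separable form $F$ of even degree $n=2d$ in $\bu=(u_1,u_2)$. The surface $x^2+\Delta y^2=f(z)$ then has the smooth projective model
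\[
X:\quad x^2+\Delta y^2=t^2F(\bu),
\]
where $(x,y,t)\ne0$, $\bu\neq0$, and $(x,y,t;\bu)$ is identified with $(c'c^dx,c'c^dy,c't;c\bu)$. We call $X$ a Ch\^atelet surface if $n=4$, and a generalized Ch\^atelet surface for arbitrary $n$. Woo \cite{W1} proved Manin's conjecture for Ch\^atelet surfaces over $\Q$ with an anticanonical height. Here we treat all heights and all number fields.

The qualitative theory is due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}, who showed that $X(k)$ is dense in the Brauer--Manin set when $n=4$. The geometry is governed by the conic bundle $\pi:X\to\bP^1$ given by $\bu$. If $\cF$ is the class of a fibre and $D=\{t=0\}$, then $-K_X=D+2\cF$.

Let $L$ be a big line bundle on $X$ with a continuous adelic metric, let $H_L$ be the associated height, and put
\[
N(X,L,B)=\#\{\bx\in X(k):H_L(\bx)\le B\}.
\]
Let $a$ be the least number for which the \emph{adjoint class} $aL+K_X$ lies in the effective cone $\Eff(X)$. Let $b$ be the codimension of the smallest face containing this class. The conjecture of Batyrev and Manin \cite{BM}, refined by Peyre \cite{Pe} and by Batyrev and Tschinkel \cite{BT2}, takes the following form. No exceptional set will be needed.

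\begin{conjecture}\label{conj}
If $X(k)$ is Zariski dense, then $N(X,L,B)\sim c(X,L)B^a(\log B)^{b-1}$.
\end{conjecture}

The constant depends on the Iitaka dimension of the adjoint class, which is $0$ or $1$. If it is $1$, then $c(X,L)$ is the sum of Peyre's constants, for the height $H_L^a$, of the smooth fibres of the Iitaka fibration above rational points. If it is $0$, we call $L$ \emph{adjoint rigid}, and we let $U$ be the complement of the unique effective $\Q$-divisor in the adjoint class. Since $aL|_U=-K_U$, the metric on $L$ and the self-dual measures on the fields $k_v$ define measures $\tau_{L,v}$ on $U(k_v)$. Put
\[
\tau_L=L^*(1,\Pic U_{\bar k})\prod_vL_v(1,\Pic U_{\bar k})^{-1}\tau_{L,v},\qquad
\alpha(U)=\int_{\Eff(U)^\vee}e^{\langle K_U,y\rangle}dy .
\]
Here $*$ denotes the leading Laurent coefficient, $L_v=1$ for $v\mid\infty$, and $dy$ is normalized by the lattice dual to $\Pic U$. With $\beta(U)=\#(\Br U/\Br k)$, the prediction is
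\begin{equation}\label{eq:c}
c(X,L)=\frac{a^{b-1}\alpha(U)\beta(U)}{(b-1)!}\,\tau_L\big(U(\A_k)^{\Br U}\big).
\end{equation}
For this use of $\Br U$, see \cite[\S8]{CLTT} and \cite{LS}.

Most earlier work concerns $k=\Q$, $n=4$ and $L=-K_X$. Browning \cite{Br} proved the upper bound for $\Delta>0$. The asymptotic formula for $\Delta=1$ is due, according to the factorization of $f$, to de la Bret\`eche, Browning and Peyre \cite{BBP}, de la Bret\`eche and Browning \cite{BB}, de la Bret\`eche and Tenenbaum \cite{BTe3}, and Destagnol \cite{De}. Woo \cite{W1} proved it for all $\Delta$ and $f$, for one explicit metric, with relative error $O((\log B)^{-10^{-10}})$. She determined when her constant vanishes, and compared it with Peyre's in a special case.

Frei and Loughran \cite{FL} studied the classes $-K_X+\gamma\cF$ on conic bundles over number fields. For the surfaces $X$, their results cover every $\gamma>0$. We know of no earlier treatment of $\gamma<0$, or of general classes when the Picard rank exceeds two.

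Call a singular fibre of $X_{\bar k}\to\bP^1$ \emph{active} if none of its components occurs in an effective $\Q$-divisor of class $aL+K_X$. Let $n(L)\le n$ be the number of active fibres.

\begin{thm}\label{thm:main}
Let $X$ be a generalized Ch\^atelet surface over a number field $k$, and let $L$ be a big line bundle with an adelic metric. Then $N(X,L,B)\ll B^a(\log B)^{b-1}$. If $n(L)\le4$, then
\[
N(X,L,B)=\big(c(X,L)+o(1)\big)B^a(\log B)^{b-1},
\]
and $c(X,L)>0$ unless $X(k)$ is finite. If in addition $n\le 4$ or $L$ is adjoint rigid, then $c(X,L)=0$ only if $X$ has a local or Brauer--Manin obstruction to rational points.
\end{thm}

We show in Lemma \ref{lem:cone} that $n(L)\le4$ whenever $L$ is nef.

\begin{corollary}\label{cor:main}
Over any number field, Conjecture \ref{conj} holds for all big line bundles on Ch\^atelet surfaces, and for all nef and big line bundles on generalized Ch\^atelet surfaces.
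\end{corollary}

\begin{example}
Let $k=\Q$, $n=4$ and $X(\Q)\ne\emptyset$, and let $\rho$ be the Picard rank. Represent points by integers with $\gcd(x,y,t)=\gcd(u_1,u_2)=1$, and put $w=\max(|u_1|,|u_2|)$. For rational $\lambda>0$, the function $w^{\lambda-2}\max(|x|,|y|,|t|w^2)$ is a height for $D+\lambda\cF$. The number of points of height at most $B$ is asymptotic to a positive multiple of
\[
B\quad(\lambda>2),\qquad B(\log B)^{\rho-1}\quad(\lambda=2),\qquad B^{2/\lambda}(\log B)^{\rho-2}\quad(\lambda<2).
\]
The first range is that of \cite{FL}, and the second is that of \cite{W1}.
\end{example}

The proof also gives strong approximation on $X\setminus D$, with no place omitted. Over $\Z$, the integral points of $X\setminus D$ are the solutions of $x^2+\Delta y^2=F(\bu)$ with $\gcd(u_1,u_2)=1$, up to scaling by $c=\pm1$.

\begin{corollary}\label{cor:strong}
If $n\le4$ and $U=X\setminus D$, then $U(k)$ is dense in $U(\A_k)^{\Br U}$.
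\end{corollary}

\begin{remark}
We give no error term, since the metrics are only assumed continuous. We also do not obtain an asymptotic formula when $n(L)\ge6$. That case includes $L=-K_X$ for $n\ge6$, where such a formula would show that the Brauer--Manin obstruction is the only one.
\end{remark}

Three ingredients take us past the anticanonical class. The first is a sharp upper bound for heights that are slightly smaller than $H_L$. It reduces the theorem to the equidistribution of integral points on $U$.

The second concerns the Hecke characters of $K$ that arise from Poisson summation on the fibres. We apply Poisson summation as Batyrev and Tschinkel \cite{BT1} do for tori. For $L=-K_X$, the sum over $t$ removes every nontrivial character. When $U$ omits $D$, the variable $t$ is essentially bounded, so this cancellation is lost. Following Heath-Brown \cite{HB} and Woo \cite{W1}, one can still discard a cusp form whose base change to a residue field of $f$ stays cuspidal. The related sums in \cite{W2} are evaluated under a hypothesis that excludes the other cusp forms. We show that those other forms belong to the main term.

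The third is the identification of the surviving characters with $\Br U/\Br k$. This group can be larger than $\Br X/\Br k$; see Example \ref{ex:Br}.

The divisor sums themselves are treated by the lattice method of Daniel \cite{Da}, together with Hooley's $\Delta$-function as in \cite{BTe3}. Daniel's method was first used over number fields by Frei and Sofos \cite{FS}.

\section{Outline}

This section is informal. Take $k=\Q$ and $L=D+\lambda\cF$. A point above $P\in\bP^1(\Q)$ has height about $tH(P)^\lambda$, and on average each pair $(t,P)$ accounts for $(\log H(P))^{\rho-2}$ points. If $\lambda>2$, then most points of bounded height have $H(P)$ bounded, and we add up conics. If $\lambda=2$, then all dyadic ranges for $t$ contribute. If $\lambda<2$, then most points have $t$ bounded, and we are counting integral points on $X\setminus D$.

In general, most points have bounded height with respect to the adjoint divisor. We prove this in \S\ref{sec:upper}. In \S\ref{sec:red} we insert a compactly supported weight and expand in Hecke characters of $K$. The cuspidal characters are removed in \S\ref{sec:cusp}. Each remaining character gives a weighted sum of a product of functions $1\star\chi_i$, one for each active factor of $F$. We evaluate these sums in \S\S\ref{sec:eis}--\ref{sec:asymp}, and this is the only step that needs $n(L)\le4$. The constant is identified in \S\ref{sec:const}.

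\section{Background and notation}

\subsection{Notation}
After a linear change of $\bu$, we assume that $\deg f=n$.
\begin{itemize}
\item We write $m=[k:\Q]$. Absolute values $|\cdot|_v$ are the moduli of Haar measure, and $q_v$ is the size of the residue field. We put $\|\bu\|_v=\max(|u_1|_v,|u_2|_v)$ and $H(P)=\prod_v\|\bu\|_v$ for $P=(u_1:u_2)$.
\item We write $A=k[z]/(f)=k[\theta]=\prod_{i\in I}k_i$, with $k_i=k(\theta_i)$, $n_i=[k_i:k]$ and $K_i=k_i\otimes_kK$. The character of $K/k$ is $\chi$, and $\chi_i=\chi\circ N_{k_i/k}$. We call $i$ \emph{split} if $\chi_i=1$.
\item The norm one torus $T$ of $K/k$ acts on $X$ by multiplying $\xi=x+y\sqrt{-\Delta}$. Let $V=\{tF\ne0\}$. Its points are the pairs $(\xi,\bu)$ with $\xi\bar\xi=F(\bu)\neq0$, up to the scaling $(c^d\xi,c\bu)$. Its fibres $V_P$ are $T$-torsors. The set $X(k)\setminus V(k)$ is finite.
\item The finite set of places $S$ contains the infinite ones, and $\cO_S$ is principal. For $v\notin S$ we require that $q_v>2n$, that $v$ is unramified over $\Q$, that $f$ is integral, and that $2\Delta$, the discriminant of $f$ and its leading coefficient are units. We enlarge $S$ as needed, and implied constants may depend on it. A subscript $S$ denotes a product over $v\in S$. A superscript $S$ removes those Euler factors. We write $\zeta=\zeta_k$.
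\item Ideals are ideals of rings of $S$-integers, and $N$ is the absolute norm. An ideal of $A$ is a tuple $\fn=(\fn_i)$, and $\fP$ denotes a prime of $A$. We write $\tau(\fn)$ and $\omega(\fn)$ for the numbers of divisors and of prime divisors in $A$.
\end{itemize}

We represent $P\in\bP^1(k)$ by a primitive vector $\bu\in\cO_S^2$, and we put $\fn(P)=(u_1-\theta u_2)$. Sums over $P$ exclude the zeros of $F$. Call an ideal of $A$ \emph{admissible} if its primes have degree one over $k$ and lie above distinct primes of $k$. Then $\fn(P)$ is admissible. For admissible $\fd$, the lattice
\[
\Lambda_\fd=\{\bu\in\cO_S^2:\fd\mid u_1-\theta u_2\}
\]
has index $N\fd$.

\subsection{The effective cone}
Over $\bar k$, the divisor $D$ is the union of the disjoint conjugate sections $D^+=\{t=\xi=0\}$ and $D^-=\{t=\bar\xi=0\}$. The fibre above a root $z_0$ of $f$ consists of two $(-1)$-curves. One is $\Gamma_{z_0}=\{\xi=0,\ z=z_0\}$, which meets $D^+$, and the other meets $D^-$. We have
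\begin{equation}\label{eq:div}
\operatorname{div}\big(\xi/(tu_2^d)\big)=D^+-D^-+\sum_{z_0}\Gamma_{z_0}-d\,\pi^*(\infty),
\end{equation}
so $(D^\pm)^2=-d$.

The $k$-components of the $i$-th singular fibre correspond to the field factors of $K_i$. Namely, they are the images of the curve $\{\xi=0,\ z=\theta_i\}$ over these factors. If $i$ is split, there are two components $C_i$ and $C_i'$, with $C_i+C_i'\sim n_i\cF$ and $C_i\cdot D^+=n_i/2$. The classes $D$, $\cF$ and $C_i$ form a basis of $\Pic X\otimes\Q$.

Every nonempty complete linear system on $X_{\bar k}$ has a $T$-invariant member. The invariant curves are $D^\pm$ and the components of fibres. Averaging over the Galois group, we see that $D$, $\cF$, $C_i$ and $C'_i$ generate $\Eff(X)$. After interchanging $C_i$ and $C_i'$ where necessary, the adjoint class is therefore
\[
E=\delta D+\gamma_0\cF+\sum_{i\text{ split}}\gamma_iC_i
\]
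with nonnegative rational coefficients. Since it lies on the boundary of the cone, $\delta\gamma_0=0$. Put $\gamma_i=0$ for nonsplit $i$, and define
\[
J=\{i\in I:\gamma_i=0\},\quad J_s=\{i\in J:i\text{ split}\},\quad r=\#J_s,\quad
R(\fn)=\prod_{i\in J}(1\star\chi_i)(\fn_i).
\]

\begin{lemma}\label{lem:cone}
\leavevmode
\begin{enumerate}
\item Suppose that $\gamma_0>0$, or that $\delta>0$ and $J=\emptyset$. Then $X$ has a fibration $\pi'$ in curves of genus zero such that $E$ is vertical and contains a positive multiple of a fibre. We have $b=1$ and $n(L)=0$.
\item Otherwise $L$ is adjoint rigid and $n(L)=\sum_{i\in J}n_i$. We have $b=r+2$ if $\delta=0$, and $b=r+1$ if $\delta>0$.
\item If $L$ is nef, then $n(L)\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\gamma_0>0$, take $\pi'=\pi$. In the other case every $i$ is split. We can then write $F=cG\bar G$ over $K$, where the roots of $\bar G$ are those $z_0$ with $\Gamma_{z_0}\subset\bigcup C_i$. By \eqref{eq:div}, the zeros and poles of $\xi/(tG)$ are disjoint and add up to $D+\sum C_i$. So this function defines a morphism $\pi'$ to a conic, with $D+\sum C_i$ as a fibre. In both cases the smallest face containing $E$ is generated by all the vertical curves, and these span a hyperplane.

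(2) Contract the $C_i$ with $i\notin J$, to obtain a smooth surface $X'$. The images of $D^\pm$ are disjoint and have self-intersection $-\frac12\sum_{i\in J}n_i$. Hence the geometric components of $E$ have negative definite intersection matrix. So $E$ is rigid, and its $k$-components generate the smallest face and are linearly independent. This gives $n(L)$ and $b$.

(3) We may assume that we are in case (2), where $aL=(1+\delta)D+2\cF+\sum\gamma_iC_i$. Intersecting with a geometric component of $C_i$ gives $\gamma_i\le1+\delta$. Intersecting with $D^+$ then gives
\[
0\le2-(1+\delta)\frac n2+\sum_i\gamma_i\frac{n_i}2\le2-(1+\delta)\frac{n(L)}2.\qedhere
\]
\end{proof}

\subsection{Local heights and measures}\label{ss:local}
On $V(k_v)$, with $t=1$, put
\[
h_{D,v}=\max\big(1,\ |x|_v\|\bu\|_v^{-d},\ |y|_v\|\bu\|_v^{-d}\big),\qquad
\kappa_v=\max\big(1,\ \|\bu\|_v^n/|F(\bu)|_v\big).
\]
The product formula gives $\kappa_S(P)\ll H(P)^n$. Choose local heights $h_{C_i,v}\ge1$ for the $C_i$, defined by the obvious $\cO_S$-model when $v\notin S$. Let $h_D$ and $h_{C_i}$ be the products over all $v$, and put $h_E=h_D^\delta H(P)^{\gamma_0}\prod_i h_{C_i}^{\gamma_i}$. For $S$ large and $\bx\in V_P(k)$, we have
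\begin{equation}\label{eq:height}
H_L(\bx)^a=H(P)^{2+\gamma_0}\prod_ve_v(\bx)\asymp H(P)^2h_D(\bx)h_E(\bx).
\end{equation}
Here $e_v=h_{D,v}^{1+\delta}\prod_ih_{C_i,v}^{\gamma_i}$ for $v\notin S$. For $v\in S$, the function $e_v$ is continuous and has the same order of magnitude as this expression.

Let $\nu_v$ be the measure given by the invariant form $dx/y$, both on $T(k_v)$ and on the fibres $V_P(k_v)$. Let $d\mu_v=\max(1,|z|_v)^{-2}dz$ on $\bP^1(k_v)$, and let $\EE_v$ denote the mean with respect to $\mu_v$. For $v\notin S$ we have $\nu_v(T(\cO_v))=L_v(1,\chi)^{-1}$ and $\mu_v(\bP^1(k_v))=1+q_v^{-1}$. The form $dz\wedge dx/y$ has divisor $-D-2\pi^*(\infty)$. So in the adjoint rigid case
\begin{equation}\label{eq:measure}
d\tau_{L,v}=e_v^{-1}\,d\nu_v\,d\mu_v .
\end{equation}

Let $v\notin S$, let $\bu$ be primitive at $v$, and put $l=\ord_vF(\bu)$. If $l>0$, then the $v$-part of $\fn(P)$ is $\fP^l$, where $\fP$ is a prime of some $k_i$ and $\chi_i(\fP)=\chi(v)$. The $T(\cO_v)$-orbits on $V_P(k_v)$ are as follows.
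\begin{itemize}
\item If $v$ is inert in $K$, there is one orbit for even $l$ and none for odd $l$. On it, $h_{D,v}$ and all the $h_{C_i,v}$ equal $1$.
\item If $v=ww'$ splits, there is one orbit for each $j\in\Z$, given by $\ord_w\xi=j$ and $\ord_{w'}\xi=l-j$. On it,
\[
h_{D,v}=q_v^{\max(0,-j,j-l)}.
\]
If $l>0$ and $i$ is split, we label $w$ so that $h_{C_i,v}=q_v^{j^*}$, where $j^*=\min(\max(j,0),l)$. All other $h_{C_{i'},v}$ equal $1$.
\end{itemize}
In the adjoint rigid case, $U(\cO_v)$ is therefore cut out by two conditions at split $v$. We need $0\le j\le l$ if $\delta>0$, and we need $j\le0$ if $l>0$ and $i\notin J$.

\subsection{Hooley's $\Delta$-function}
For an ideal $\fa$ and a character $\chi'$ of a number field, put
\[
\Delta(\fa,\chi')=\sup_{Y>0,\ 0\le h\le1}\Big|\sum_{\fd\mid\fa,\ Y<N\fd\le e^hY}\chi'(\fd)\Big|,\qquad\Delta(\fa)=\Delta(\fa,1).
\]
For coprime ideals we have $\Delta(\fa\fb,\chi')\le\tau(\fa)\Delta(\fb,\chi')$. The following result extends work of de la Bret\`eche and Tenenbaum \cite{BTe2}, to whom its first part is due.

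\begin{thm}[Sofos, {\cite[Theorems 1.1 and 1.2]{So}}]\label{thm:sofos}
Let $\chi'$ be a Hecke character of order two of a number field. For every $\epsilon>0$ and $Y\ge2$,
\[
\sum_{N\fa\le Y}\Delta(\fa)\ll Y(\log Y)^\epsilon,\qquad\sum_{N\fa\le Y}\Delta(\fa,\chi')^2\ll Y(\log Y)^\epsilon .
\]
\end{thm}

\subsection{A sieve on the projective line}
The next lemma is a version over $k$ of results in \cite{BTe1,BS}, with an extra weight near the roots of $f$. The method is that of Shiu \cite{Sh} and of Nair and Tenenbaum \cite{NT}. Put $\varsigma(\fa)=\prod_{\fP\mid\fa}(1+2n/N\fP)$.

\begin{lemma}\label{lem:sieve}
There is $\eta_0=\eta_0(k,f,S)>0$ with the following property. Let $G\ge0$ be a function on the ideals of $A$, with $G(1)=1$ and $G(\fa\fb)\le\tau(\fa)^CG(\fb)$ for coprime $\fa,\fb$. Then for $Q\ge2$,
\[
\sum_{H(P)\le Q}\kappa_S(P)^{\eta_0}G(\fn(P))\ll_C Q^2\mathcal M,\qquad
\mathcal M=(\log Q)^{-\#I}\sum_{N\fa\le Q}\frac{G(\fa)\varsigma(\fa)}{N\fa}.
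\]
\end{lemma}

\begin{proof}
Each $P$ has a representative $\bu\in\cO_k^2$ that is primitive outside $S$, has content of bounded norm, and has Euclidean length $O(Q^{1/m})$. Let $\Theta\ge1$, and suppose that $\kappa_S(P)\ge\Theta^{\#S}$. Then $\kappa_v(P)\ge\Theta$ for some $v\in S$. For large $\Theta$, this puts $P$ within $O(1/\Theta)$ of a root of $f$ in $k_v$.

Hence $\bu$ lies in one of $O(1)$ sets $\mathcal A$, each the intersection of a convex body of diameter $O(Q^{1/m})$ with a sublattice of $\cO_k^2$ defined by congruences at $S$. The ratio $\mathcal X$ of volume to covolume is $O(Q^2/\Theta)$. Each residue class modulo an ideal $\fq$ prime to $S$ contains $\mathcal X/N\fq^2+O(Q^{2-1/m})$ points of $\mathcal A$.

We show that the sum of $G(\fn(P))$ over the $P$ represented in $\mathcal A$ is $O(\mathcal X\mathcal M+Q^{2-c})$, with $c=c(k)>0$. Since $\kappa_S\ll Q^n$, the lemma then follows by summing over dyadic $\Theta$.

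Put $Z=Q^{1/(10m)}$. Let $\fa$ be admissible with $N\fa\le Z$, and let $2\le Y\le Z$. Consider the $\bu\in\mathcal A\cap\Lambda_\fa$ such that every prime $\fp\notin S$ with $\fp\mid F(\bu)$ and $N\fp<Y$ lies below a prime of $\fa$. By the fundamental lemma of the sieve with level $Z$, and the prime ideal theorem in the $k_i$, their number is
\begin{equation}\label{eq:fund}
\ll\frac{\mathcal X\varsigma(\fa)}{N\fa\,(\log Y)^{\#I}}+Z^5Q^{2-1/m}.
\end{equation}
Since $G(\fn(P))\ll Q^\epsilon$, the last term is acceptable even after summing over $\fa$.

Order the prime powers exactly dividing $\fn=\fn(P)$ by the norms of their primes. Let $\fa$ be the longest initial product with $N\fa\le Z$. Let $Y$ be the norm of the next prime, or $\infty$ if there is none. If $Y\ge Z^{1/2}$, then $G(\fn)\ll G(\fa)$, and \eqref{eq:fund} with $Z^{1/2}$ in place of $Y$ suffices.

Suppose that $Y<Z^{1/2}$, and that either $N\fa\le Z^{1/2}$ or $Y\le(\log Q)^2$. Then $\fn$ has a divisor with norm in $(Z^{1/2},Z]$ that is either a proper prime power or a product of primes of norm at most $(\log Q)^2$. The reciprocal norms of such ideals sum to $O(Z^{-1/9})$, by Rankin's trick with exponent $1/4$ for the second kind. So these $P$ contribute $O(Q^{2-c})$.

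In the remaining case, $N\fa>Z^{1/2}$ and $Z^{1/(j+1)}\le Y<Z^{1/j}$ for some $j$ with $2\le j\le\log Z/\log\log Q$. Here $G(\fn)\le C_1^jG(\fa)$ for a constant $C_1$. Fix $M$ with $e^{M/2}>2C_1$, and put $\sigma=Mj/\log Z$, so that $\sigma\le1/4$ for large $Q$. Then
\[
1\le e^{-Mj/2}N\fa^\sigma=e^{-Mj/2}\sum_{\fb\mid\fa,\ (\fb,\fa/\fb)=1}\ \prod_{\fP^l\|\fb}(N\fP^{l\sigma}-1).
\]
Also $G(\fa)\le\tau(\fb)^CG(\fa/\fb)$ and $\sum_{N\fP<Z^{1/j}}(N\fP^\sigma-1)/N\fP\ll_M1$. So the sum of $G(\fa)\varsigma(\fa)/N\fa$ over these $\fa$ is $O(e^{-Mj/2}(\log Q)^{\#I}\mathcal M)$. By \eqref{eq:fund}, this case contributes $O(\mathcal X\mathcal M\sum_jj^{\#I}2^{-j}+Q^{2-c})$.
\end{proof}

If $G\le\tau^C$ is multiplicative, the bound in Lemma \ref{lem:sieve} is
\begin{equation}\label{eq:mult}
\ll Q^2\exp\Big(\sum_{N\fP\le Q}\frac{G(\fP)-1}{N\fP}\Big).
\end{equation}
This is $O(Q^2(\log Q)^r)$ whenever $G(\fP)\le R(\fP)+O(N\fP^{-c})$ for some $c>0$. Since $\varsigma(\fa)\ll(\log 2N\fa)^\epsilon$, Theorem \ref{thm:sofos} also gives
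\begin{align}
\sum_{H(P)\le Q}\prod_{i\in J}\Delta(\fn_i(P))&\ll Q^2(\log Q)^\epsilon,\label{eq:D1}\\
\sum_{H(P)\le Q}\prod_{i\in J}\Delta(\fn_i(P),\chi_i)^2&\ll Q^2(\log Q)^\epsilon\qquad\text{if }r=0.\label{eq:D2}
\end{align}

\section{Upper bounds}\label{sec:upper}

In this section $n(L)$ is arbitrary. Put $\Xi=h_{D,S}\,\kappa_S\ge1$. The sets $\{\Xi\le Y\}$ are compact in $V(k_S)$.

\begin{prop}\label{prop:upper}
There is $\eta>0$ such that, for $B\ge2$,
\[
\#\big\{\bx\in V(k):H_L(\bx)^a\le B\,h_E(\bx)^{1/2}\,\Xi(\bx)^\eta\big\}\ll B(\log B)^{b-1}.
\]
\end{prop}

\begin{proof}
Take $\eta=\min(\eta_0/3,1/4,1/n)$. Fix $P$ and its representative $\bu$. The integers $j_v$ of \S\ref{ss:local} are determined by the $j_v^*$ and by the ideal
\[
\ft=\prod_v w^{\max(0,j_v-l_v)}w'^{\,\max(0,-j_v)}
\]
of $K$, whose norm is $\prod_{v\notin S}h_{D,v}$. Fix these data, and a power of two $Y$ with $Y\le h_{D,S}<2Y$.

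Then $\xi$ is determined up to an $S$-unit. For every extension of $|\cdot|_v$ to $K$ with $v\in S$, the equation $\xi\bar\xi=F(\bu)$ gives $(Y\kappa_S)^{-1}\ll|\xi|_v\|\bu\|_v^{-d}\ll Y$. By the unit theorem, there are $O((Y\kappa_S)^\eta)$ choices for $\xi$.

Let $h=\prod_i\prod_{v\notin S}h_{C_i,v}^{\gamma_i}$, which depends only on $P$ and the $j_v^*$. The sum of $h^{-1/4}$ over all possible $(j_v^*)$ is at most $G(\fn(P))$, where $G$ is multiplicative and
\[
G(\fP^l)=R(\fP^l)\quad(i\in J),\qquad G(\fP^l)=\sum_{j=0}^lN\fP^{-j\gamma_i/4}\quad(i\notin J).
\]
By \eqref{eq:mult},
\begin{equation}\label{eq:G}
\sum_{H(P)\le Q}\kappa_S(P)^{3\eta}G(\fn(P))\ll Q^2(\log 2Q)^r\qquad(Q\ge1).
\end{equation}
By \eqref{eq:height}, the height condition implies
\begin{equation}\label{eq:cond}
N\ft^{1+\delta/2}\,Y^{1/2}H(P)^{2+\gamma_0/2}\,h^{1/2}\kappa_S^{-\eta}\le CB .
\end{equation}

Suppose that $\delta=0$. Since $\kappa_S^\eta\ll H(P)$, we have $H(P)\ll B$. Summing over $\ft$, $Y$ and $(j_v^*)$ bounds the count by
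\[
\ll B\sum_{H(P)\ll B}\frac{\kappa_S(P)^{2\eta}G(\fn(P))}{H(P)^{2+\gamma_0/2}}.
\]
By \eqref{eq:G}, this is $O(B)$ if $\gamma_0>0$ and $O(B(\log B)^{r+1})$ if $\gamma_0=0$.

Suppose that $\delta>0$, so that $\gamma_0=0$ and $b=r+1$. Put $B'=CB\,N\ft^{-1-\delta/2}Y^{-1/2}$. We detect \eqref{eq:cond} by the inequality $\mathbf 1_{Z\le1}\le\min(Z^{-1/2},Z^{-2})$. For fixed $\ft$ and $Y$, the count is then
\[
\ll Y^\eta\sum_P\kappa_S(P)^{3\eta}G(\fn(P))\min\Big(\frac{B'^{1/2}}{H(P)},\frac{B'^2}{H(P)^4}\Big)\ll Y^\eta B'(\log B)^r .
\]
The sums over $\ft$ and $Y$ converge.
\end{proof}

This proves the upper bound in Theorem \ref{thm:main}. Replacing $B$ by $BY^{-1/2}$ or by $BY^{-\eta}$, we also obtain, for $B\ge2Y\ge2$,
\begin{align}
\#\{\bx\in V(k):H_L^a\le B,\ h_E>Y\}&\ll Y^{-1/2}B(\log B)^{b-1},\label{eq:tail1}\\
\#\{\bx\in V(k):H_L^a\le B,\ \Xi>Y\}&\ll Y^{-\eta}B(\log B)^{b-1}.\label{eq:tail2}
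\end{align}
The estimate \eqref{eq:tail1} is unaffected by enlarging $S$.

\section{Initial reductions}\label{sec:red}

\subsection{Adjoint classes of Iitaka dimension one}
In case (1) of Lemma \ref{lem:cone}, $h_E(\bx)$ dominates a positive power of the height of $\pi'(\bx)$. So the points of $V(k)$ with $h_E\le Y$ lie on finitely many fibres of $\pi'$, and these fibres are smooth.

On a smooth fibre, $H_L^a$ is an anticanonical height. Hence the number of its points with $H_L^a\le B$ is $(c'+o(1))B$, where $c'$ is its Peyre constant \cite[Corollaire 6.2.18]{Pe}. Letting $Y\to\infty$ in \eqref{eq:tail1}, we find that $\sum c'$ converges and that $N(X,L,B)=(\sum c'+o(1))B^a$. The sum is positive if $V(k)\ne\emptyset$. This way of summing over fibres follows \cite{FL}.

\subsection{Reduction to integral points}
From now on $L$ is adjoint rigid and $n(L)\le4$. We may assume that $X(\A_k)\neq\emptyset$. Put
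\[
\mathcal U_S=U(k_S)\times\prod_{v\notin S}U(\cO_v),\qquad H_0(\bx)=H(P)^2\prod_{v\notin S}h_{D,v}(\bx).
\]
On $V(k)\cap\mathcal U_S$ we have $H_L^a=e_SH_0$. We write $C_c^\infty$ for compactly supported functions that are smooth at the infinite places and locally constant at the finite ones. For $\Phi\in C_c^\infty(V(k_S))$, define
\[
N_\Phi(B)=\sum_{\bx\in V(k)\cap\,\mathcal U_S,\ H_0(\bx)\le B}\Phi(\bx).
\]

\begin{prop}\label{prop:equi}
The group $\Br U/\Br k$ is finite. For all sufficiently large $S$ and all $\Phi$,
\[
\lim_{B\to\infty}\frac{N_\Phi(B)}{B(\log B)^{b-1}}=\frac{\alpha(U)\beta(U)}{(b-1)!}\int_{\mathcal U_S^{\Br U}}\Phi\,e_S\,d\tau_L .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Phi\ge0$. If $e_S$ lies in $[c,c']$ on the support of $\Phi$, then the sum of $\Phi(\bx)$ over $\bx\in V(k)\cap\mathcal U_S$ with $H_L^a\le B$ lies between $N_\Phi(B/c')$ and $N_\Phi(B/c)$. By fine partitions of unity, Proposition \ref{prop:equi} therefore holds with $H_L^a$ in place of $H_0$, and with $\Phi$ in place of $\Phi e_S$.

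Let $\Phi$ increase to $1$, using \eqref{eq:tail2}. Then let $S$ increase, using \eqref{eq:tail1}; a point outside $U(\cO_v)$ has $h_E\ge q_v^{c}$ for a fixed $c>0$. Monotone convergence gives the asymptotic formula with the constant \eqref{eq:c}. This constant is finite by Proposition \ref{prop:upper}.

The set $U(\A_k)^{\Br U}$ is open, so it has positive measure if it is nonempty. Since $\Br U/\Br k$ is finite, Harari's formal lemma (\cite{Ha}, \cite[Theorem 13.4.3]{CS}) shows that it is nonempty whenever $X(\A_k)^{\Br X}$ is. This proves the assertions about $c(X,L)$ for adjoint rigid $L$. Finally, if $n\le4$ and there is no obstruction, then the case $L=-K_X$ shows that $X(k)$ is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}]
Take $L=D+\cF$, so that $a=2$ and $E=D$. For large $S$, a nonempty open subset of $U(\A_k)^{\Br U}$ contains a set $\mathcal W\times\prod_{v\notin S}U(\cO_v)$, with $\mathcal W\subset V(k_S)$ open and nonempty. Apply Proposition \ref{prop:equi} to a nonzero $\Phi\ge0$ supported in $\mathcal W$.
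\end{proof}

\subsection{Hecke characters}
For a unitary Hecke character $\psi$ of $K$, put $\psi^\flat(\xi)=\psi(\xi/\bar\xi)$. By Hilbert's Theorem 90, $\psi^\flat$ and $\psi|_{T(\A_k)}$ determine each other. We write $\psi|_k$ for the restriction of $\psi$ to the ideles of $k$. Under class field theory, this restriction corresponds to corestriction.

\begin{lemma}\label{lem:tate}
A Hecke character of $K$ of finite order with trivial restriction to $k$ equals $\psi^\flat$ for some $\psi$ of finite order.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the group ring of $K/k$. The characters of finite order form the group $H^2(k,\mathcal R)$. By the sequence $0\to\Z(\chi)\to\mathcal R\to\Z\to0$, the given character comes from $H^2(k,\Z(\chi))$. By the sequence $0\to\Z\to\mathcal R\to\Z(\chi)\to0$ and Tate's theorem $H^3(k,\Z)=0$ \cite[\S6]{Se}, the map $H^2(k,\mathcal R)\to H^2(k,\Z(\chi))$ is onto. The composite of the two maps is $\psi\mapsto\psi^\flat$.
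\end{proof}

Let $A'=\prod k_i'$, where $k_i'=K_i$ for $i\in J$, and $k_i'$ is the factor of $K_i$ belonging to $C_i'$ for $i\notin J$. The field factors of $A'$ correspond to the components of singular fibres that meet $U$.

Call $\psi$ \emph{Eisenstein} if $\psi^\flat\circ N_{K_i/K}=1$ for all $i\in J$. An invariant Hecke character of a quadratic extension factors through the norm. So $\psi$ is Eisenstein exactly when there is a Hecke character $\varphi=(\varphi_i)$ of $A$ with
\begin{equation}\label{eq:a}
\varphi\circ N_{A'/A}=\psi\circ N_{A'/K}.
\end{equation}
Each $\varphi_i$ is then unique up to multiplication by $\chi_i$.

If $\delta>0$, then $J\ne\emptyset$. Norm groups have finite index, so the Eisenstein characters give only finitely many $\psi^\flat$, all of finite order. For each of them we fix a $\psi$ of finite order by Lemma \ref{lem:tate}, and we include its ramified places in $S$.

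The compact group $T(\A_k)/T(k)\prod_{v\notin S}T(\cO_v)$ embeds in $\A_K^\times/K^\times\prod_{w\nmid S}\cO_w^\times$. So each of its characters extends to a unitary Hecke character of $K$ unramified outside $S$. Let $\Psi$ consist of one extension of each. We take $\psi=1$ for the trivial character, and when $\delta>0$ we use the Eisenstein characters just fixed.

\subsection{Poisson summation}
Let $\Omega=\{\bu\in k_S^2:F(\bu)\in k_S^\times\}$. For $\psi\in\Psi$ and $\bu\in\Omega$, put
\[
W_\psi(\bu)=\int_{\xi\bar\xi=F(\bu)}\Phi(\xi,\bu)\psi_S(\xi)\,d\nu_S .
\]
For $v\notin S$, let $Z_v(s)=\sum\psi_v(\xi)h_{D,v}^{-s}$, summed over the $T(\cO_v)$-orbits in $V_P(k_v)\cap U(\cO_v)$. Write $\prod_{v\notin S}Z_v(s)=\sum_{h\ge1}a_{\psi,P}(h)h^{-s}$.

The torus $T$ has Tamagawa number $2$ \cite{On}. So $T(k)$ has covolume $2L^S(1,\chi)$, if we use $\nu_S$ at $S$ and give mass one to $T(\cO_v)$ for $v\notin S$. The weight defining $N_\Phi(B)$ is smooth and compactly supported on each $V_P(\A_k)$. Poisson summation on each fibre gives
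\begin{equation}\label{eq:poisson}
N_\Phi(B)=\frac1{2L^S(1,\chi)}\sum_{\psi\in\Psi}N_\psi(B),\qquad
N_\psi(B)=\sum_PW_\psi(\bu)\sum_{h\le B/H(P)^2}a_{\psi,P}(h).
\end{equation}
A fibre without rational points has no adelic points, by the Hasse norm theorem, so it contributes zero to both sides.

The function $W_\psi$ vanishes unless $\psi$ is trivial on a fixed compact open subgroup of the finite adelic points of $T$. The archimedean parameters of such characters of $T$ lie in a lattice, and they determine the character up to a bounded number of choices. Let $\mathcal C(\psi)$ be the analytic conductor of $\psi^\flat$. Integration by parts gives
\begin{equation}\label{eq:decay}
\sum_{\psi\in\Psi}\mathcal C(\psi)^M\sup|W_\psi|<\infty\qquad\text{for every }M.
\end{equation}

\section{The cuspidal contribution}\label{sec:cusp}

\subsection{The case $\delta=0$}
Here the cancellation comes from the sum over $h$, as in \cite[\S6]{W1}. Define a multiplicative function $g_0$ as follows, where $\fP$ is a prime of $k_i$ with norm $q$:
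\[
g_0(\fP^l)=\begin{cases}
\mathbf 1_{2\mid l},&\chi_i(\fP)=-1,\\
1+l\frac{q-1}{q+1},&\chi_i(\fP)=1,\ i\in J,\\
\frac q{q+1},&i\notin J.
\end{cases}
\]

\begin{prop}\label{prop:cusp0}
If $\delta=0$, then
\[
\sum_{\psi\in\Psi}N_\psi(B)=\frac{\zeta_K^{S*}(1)}{\zeta^S(2)}\,B\sum_{H(P)^2\le B}\frac{W_1(\bu)g_0(\fn(P))}{H(P)^2}+O(B(\log B)^r).
\]
\end{prop}

\begin{proof}
At a split place, the orbit with index $j$ has $\psi_v(\xi)=\psi(w')^l\psi^\flat(w)^j$. Summing geometric series, we find that $Z_v(s)/L_v(s,\psi^\flat)$ is a polynomial of degree at most two in $q_v^{-s}$. The same holds at inert places. The polynomial equals $1-q_v^{-2s}$ if $l=0$. Otherwise its constant term has modulus at most $R(\fP^l)$, and its other coefficients are $O(R(\fP^l))$.

Hence $\prod_v Z_v(s)=L^S(s,\psi^\flat)\sum_hc(h)h^{-s}$, where
\[
\sum_h|c(h)|h^{-3/4}\ll G(\fn(P)),\qquad G(\fn)=R(\fn)\prod_{\fP\mid\fn}(1+CN\fP^{-3/4}).
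\]
For $\psi=1$, the same calculation gives $\sum c(h)/h=g_0(\fn(P))/\zeta^S(2)$.

Since $\psi^\flat|_k=1$, the function $L^S(s,\psi^\flat)$ is entire unless $\psi=1$. By Perron's formula and the convexity bound \cite[Chapter 5]{IK}, there are $M$ and $\sigma\in[3/4,1)$ such that
\[
\sum_{N\ft\le Y}\psi^\flat(\ft)=\mathbf 1_{\psi=1}\zeta_K^{S*}(1)Y+O(\mathcal C(\psi)^MY^\sigma)\qquad(Y>0).
\]
Convolving with $c$, we obtain
\[
\sum_{h\le Y}a_{\psi,P}(h)=\mathbf 1_{\psi=1}\frac{\zeta_K^{S*}(1)}{\zeta^S(2)}g_0(\fn(P))Y+O\big(\mathcal C(\psi)^MG(\fn(P))Y^\sigma\big).
\]
Take $Y=B/H(P)^2$ and sum over $H(P)^2\le B$ and over $\psi$, using \eqref{eq:mult} and \eqref{eq:decay}.
\end{proof}

\subsection{The case $\delta>0$}
Now only $h=1$ occurs. For non-Eisenstein characters we use the saving in absolute value from \cite{HB} and \cite[\S7]{W1}.

\begin{prop}\label{prop:cusp1}
Let $\delta>0$. The non-Eisenstein characters contribute $o(B(\log B)^r)$ to \eqref{eq:poisson}. If $\psi$ is Eisenstein and $\varphi$ satisfies \eqref{eq:a}, then
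\[
N_\psi(B)=\sum_{H(P)^2\le B}W_\psi(\bu)\,\varphi_S(u_1-\theta u_2)^{-1}R(\fn(P)).
\]
\end{prop}

\begin{proof}
By \S\ref{ss:local}, we have $a_{\psi,P}(1)=\lambda_\psi(\fn(P))$, where
\[
\lambda_\psi(\fn)=\sum_{N_{A'/A}\fb=\fn}\psi(N_{A'/K}\fb).
\]
This function is multiplicative, and $|\lambda_\psi|\le R$. Under \eqref{eq:a} it equals $\varphi(\fn)R(\fn)$, with $\varphi$ unramified outside $S$. Reciprocity gives $\varphi(\fn(P))=\varphi_S(u_1-\theta u_2)^{-1}$, which proves the second assertion.

Suppose that $\psi$ is not Eisenstein. Then for some $i\in J$ and some field factor $M$ of $K_i$, the character $\psi'=\psi^\flat\circ N_{M/K}$ is nontrivial. Consider the primes $\fP$ of $k_i$ that have degree one over $k$ and satisfy $\chi_i(\fP)=1$. They have density at least $1/2$, and $R(\fP)=2$. For any prime $\mathfrak Q$ of $M$ above $\fP$,
\[
|\lambda_\psi(\fP)|=|1+\psi'(\mathfrak Q)|\le\tfrac32+\tfrac12\Re\psi'(\mathfrak Q).
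\]
The partial sums of $\sum\psi'(\mathfrak Q)/N\mathfrak Q$ are bounded. So \eqref{eq:mult} gives $N_\psi(B)\ll_\psi B(\log B)^{r-1/4}$. Uniformly in $\psi$, we also have $N_\psi(B)\ll\sup|W_\psi|\,B(\log B)^r$. The first assertion follows from \eqref{eq:decay} and dominated convergence.
\end{proof}

\section{The Eisenstein contribution}\label{sec:eis}

Let $\R_{>0}$ act on $\Omega$ by scaling the archimedean components. If a function $W$ on $\Omega$ is invariant under $\cO_S^\times\R_{>0}$, let $W^\natural$ be its average over the compact group $k_S^\times/\cO_S^\times\R_{>0}$. Put
\[
\Pi(\bu)=\prod_{i\in J}\big(1+\chi_{i,S}(u_1-\theta_iu_2)\big),\qquad c_J=\prod_{i\in J_s}\frac{n_i}2 .
\]
Suppose that $g(\fn)=\prod_vg_v$, where $g_v$ depends only on the $v$-part of $\fn$. We view $g_v$ as a function on $\bP^1(k_v)$, and we define
\[
\fS(g)=\prod_{i\in J}L^{S*}(1,\chi_i)\prod_{v\notin S}\Big(\EE_v[g_v]\prod_{i\in J}L_v(1,\chi_i)^{-1}\Big).
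\]

\begin{prop}\label{prop:eis}
Let $g=R\cdot(1\star g')\ge0$, where $g'$ is multiplicative and $g'(\fP^l)\ll1/N\fP$. Let $W$ be a continuous function of compact support on $\Omega/\cO_S^\times\R_{>0}$. Then
\[
\sum_{H(P)\le Q}W(\bu)g(\fn(P))=\Big(\frac{c_J\zeta^{S*}(1)}{2\zeta^S(2)}\fS(g)\int(W\Pi)^\natural d\mu_S+o(1)\Big)Q^2(\log Q)^r .
\]
\end{prop}

Both $g=R$ and $g=g_0$ satisfy the hypothesis. The proof is completed in \S\ref{sec:asymp}.

\subsection{Smooth weights}
It suffices to show, for $W\in C_c^\infty(\Omega)$, that
\begin{equation}\label{eq:smooth}
\sum_{\bu\text{ primitive}}W(\bu/Q^{1/m})g(\fn(P))=\Big(\frac{c_J\fS(g)}{\zeta^S(2)}\int W\Pi\,d\bu+o(1)\Big)Q^2(\log Q)^r .
\end{equation}
Indeed, \eqref{eq:smooth} expresses the vague convergence of positive measures on $\Omega$. These measures are invariant under $\cO_S^\times$, which acts freely and properly, so they also converge on the quotient. We may then restrict to $\frac12<\|\bu\|_S\le1$ and sum dyadically. In the coordinates $\bu=c(z,1)$ we have $d\bu=|c|_S\,dc\,dz$, and the class number formula gives
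\[
\int_{\{|c|_S\le Y\}/\cO_S^\times}|c|_S\,dc=\tfrac12\zeta^{S*}(1)Y^2 .
\]
This yields the constant in Proposition \ref{prop:eis}.

\subsection{Removing $g'$}
Write $g(\fn)=R(\fn)\sum_{\ff\mid\fn}g'(\ff)$. Since $\log N\ff\le\prod_{\fP^j\|\ff}(1+j\log N\fP)$, the terms with $N\ff>Y$ are bounded in total by
\[
\frac{R(\fn)}{\log Y}\prod_{\fP^l\|\fn}\Big(1+Cl^2\frac{\log N\fP}{N\fP}\Big).
\]
By \eqref{eq:mult}, they contribute $O(Q^2(\log Q)^r/\log Y)$. Put $R_\ff(\fn)=R(\fn)\mathbf 1_{\ff\mid\fn}$. Then $\fS(R_\ff)\ll N\ff^{-1/2}$, and $\fS(g)=\sum_\ff g'(\ff)\fS(R_\ff)$ converges absolutely. So it suffices to prove \eqref{eq:smooth} for $g=R_\ff$, with $\ff$ fixed.

\subsection{Expanding the convolution}
Fix a smooth nonincreasing function $\upsilon$ on $\R$ with $\upsilon(s)+\upsilon(-s)=1$, and with $\upsilon(s)=0$ for $s\ge1$. Let $\fd$ range over the ideals of $A$ with $\fd_i=(1)$ for $i\notin J$, and write $\chi(\fd)=\prod\chi_i(\fd_i)$. For $\fn=\fn(P)$, reciprocity gives $\chi_i(\fn_i)=\chi_{i,S}(u_1-\theta_iu_2)$. Pairing $\fd_i$ with $\fn_i/\fd_i$, we obtain
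\[
R(\fn)=\Pi(\bu)\sum_{\fd\mid\fn}\chi(\fd)\prod_{i\in J}\upsilon\big(\log N\fd_i-\tfrac12\log N\fn_i\big).
\]
Also $N\fn_i=|F_i(\bu)|_S$, where $F_i=N_{k_i/k}(u_1-\theta_iu_2)$. So the left side of \eqref{eq:smooth} equals
\begin{equation}\label{eq:expanded}
\sum_\fd\chi(\fd)\sum_{\substack{\bu\text{ primitive}\\ [\fd,\ff]\mid u_1-\theta u_2}}W_\fd(\bu/Q^{1/m}),\qquad
W_\fd=W\Pi\prod_{i\in J}\upsilon\Big(\log\frac{N\fd_i}{Q^{n_i/2}|F_i|_S^{1/2}}\Big).
\end{equation}
The $W_\fd$ form a \emph{bounded family}. By this we mean that they are supported in a fixed compact subset of $\Omega$, are uniformly locally constant at the finite places, and have uniformly bounded derivatives of each order. They vanish unless $N\fd_i\ll Q^{n_i/2}$ for all $i\in J$.

Put $\cL=(\log Q)^{1/200}$. Call $\fd$ \emph{large} if $n(L)=4$ and $N\fd_i>Q^{n_i/2}/\cL$ for every $i\in J$. Call it \emph{small} otherwise. Since $n(L)\le4$, the small $\fd$ that contribute satisfy $N\fd\ll Q^2/\cL$.

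\section{Level of distribution}

Put $\varrho(\fd)=N\fd^{-1}\prod_{\fP\mid\fd}(1+N\fP^{-1})^{-1}$ for admissible $\fd$, and $\varrho(\fd)=0$ otherwise. This is the probability, with respect to the normalized measures $\mu_v$, that $\fd$ divides $\fn(P)$.

\begin{prop}\label{prop:level}
Let $\mathcal D$ be the set of admissible $\fd$ with $N\fd\le CQ^2/\cL$, with $N\fd_i\le CQ^{n_i/2}$ for $i\in J$, and with $N\fd_i\le C$ for $i\notin J$. For any bounded family $(W_\fd)$,
\[
\sum_{\fd\in\mathcal D}\Big|\sum_{\bu\in\Lambda_\fd\text{ primitive}}W_\fd(\bu/Q^{1/m})-\frac{\varrho(\fd)}{\zeta^S(2)}Q^2\int W_\fd\,d\bu\Big|\ll\frac{Q^2(\log Q)^\epsilon}{\cL^{1/2}} .
\]
\end{prop}

\begin{proof}
\emph{Lattice points.} After scaling by a fixed $S$-unit, we may assume that the supports are integral at the finite places of $S$. Let $\Lambda\subset\cO_S^2$ be a submodule of finite index. The $\Z$-lattice $\Lambda^\circ=\Lambda\cap\cO_k^2$ is stable under $\cO_k$. So its first $m$ successive minima all have the order of the first one, $s_1$, and its last $m$ all have the order of the last one, $s_2$. Put $\ell(\Lambda)=s_1^m$, so that $\ell(\Lambda)\ll[\cO_S^2:\Lambda]^{1/2}$. We claim that
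\begin{equation}\label{eq:lattice}
\sum_{\bu\in\Lambda}W_\fd(\bu/Q^{1/m})=\frac{Q^2}{[\cO_S^2:\Lambda]}\int W_\fd\,d\bu+O\Big(\frac Q{\ell(\Lambda)}\Big).
\end{equation}
If $Q^{1/m}<s_2$, then the sum and the main term are both $O(Q/s_1^m)$, because $0$ is not in the support. Otherwise, apply Poisson summation on the cosets of a sublattice of bounded index in $\Lambda^\circ$. The dual vectors are $\gg1/s_2$ apart, so the error is
\[
\ll Q^2(s_1s_2)^{-m}(s_2/Q^{1/m})^{2m+1}\le Q/s_1^m .
\]
This proves \eqref{eq:lattice}.

\emph{Primitive vectors.} We detect primitivity by a M\"obius sum over the ideals $\fe$ of $\cO_S$. We have $\Lambda_\fd\cap\fe\cO_S^2=\fe\Lambda_{\fd'}$ with $\fd'=\fd/(\fd,\fe)\in\mathcal D$. Each pair $(\fe,\fd')$ comes from at most $\tau(\fe)$ ideals $\fd$. The main terms add up correctly, since
\[
\sum_\fe\frac{\mu(\fe)}{N\fe^2N\fd'}=\frac{\varrho(\fd)}{\zeta^S(2)}.
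\]

Put $Y=(\log Q)^{2\#I+2}$. The main terms with $N\fe>Y$ total $O(Q^2(\log Q)^{\#I}Y^{-1/2})$. For the corresponding lattice sums, note that a vector in the support with direction $P$ and content $\fg$ has $H(P)N\fg\ll Q$. Only $O(1)$ vectors in the support share a given pair $(P,\fg)$. By \eqref{eq:mult}, these lattice sums total
\[
\ll\sum_{N\fg>Y}\tau(\fg)^2\sum_{H(P)\ll Q/N\fg}\tau(\fn(P))\ll Q^2(\log Q)^{\#I}Y^{-1/2}.
\]
Both bounds are acceptable.

By Minkowski's theorem, the inverse of $\fe\cap\cO_k$ contains a nonzero element whose conjugates are all $O(N\fe^{-1/m})$. Hence $\ell(\fe\Lambda)\gg N\fe\,\ell(\Lambda)$. By \eqref{eq:lattice}, the errors with $N\fe\le Y$ total
\[
\ll Q(\log Q)^\epsilon\sum_{\fd\in\mathcal D}\ell(\Lambda_\fd)^{-1}.
\]

\emph{Short vectors.} Let a shortest vector of $\Lambda_\fd^\circ$ have direction $P$ and content $\fg$. Then $H(P)N\fg\ll\ell(\Lambda_\fd)\ll N\fd^{1/2}$.

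If $F(P)=0$, then $P$ is the root of a linear factor $F_i$, and $\fd_j\mid\fg$ for all $j\ne i$. There are $O(Q^{1/2})$ choices for $\fd_i$. So these $\fd$ contribute $O(Q^{1/2+\epsilon})$ to the last sum.

Otherwise $\fd\mid\fg\fn(P)$. Restrict to a dyadic box $N\fd_i\in[Y_i,2Y_i)$ for $i\in J$, and put $Y_*=\prod Y_i$. By \eqref{eq:D1}, this box contributes
\[
\ll\sum_\fg\frac{\tau(\fg)}{N\fg}\sum_{H(P)\ll Y_*^{1/2}/N\fg}\frac{\prod_{i\in J}\Delta(\fn_i(P))}{H(P)}\ll Y_*^{1/2}(\log Q)^\epsilon .
\]
For each $j\ge0$, there are $O((1+j)^3)$ boxes with $Y_*\asymp2^{-j}Q^{n(L)/2}$. Only boxes with $Y_*\ll Q^2/\cL$ occur. Summing over them gives $O(Q\cL^{-1/2}(\log Q)^{2\epsilon})$.
\end{proof}

\section{Large moduli and Hooley's $\Delta$-function}

\begin{prop}\label{prop:large}
The large $\fd$ contribute $o(Q^2(\log Q)^r)$ to \eqref{eq:expanded}.
\end{prop}

\begin{proof}
We may assume that $n(L)=4$. For fixed $\bu$, the sum over large $\fd$ factors over $i\in J$. By partial summation, the $i$-th factor is $O(\Delta(\fn_i,\chi_i)\log\cL)$. So the contribution is
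\begin{equation}\label{eq:large}
\ll(\log\cL)^4\sum_{P\in\mathcal E}\prod_{i\in J}\Delta(\fn_i(P),\chi_i).
\end{equation}
Here $\mathcal E$ is the set of $P$ such that $H(P)\ll Q$, each $N\fn_i(P)\asymp Q^{n_i}$, and $\fn(P)$ has a large divisor $\fd$ with all $N\fd_i\ll Q^{n_i/2}$. If $r\ge1$, then \eqref{eq:D1} finishes the proof. So let $r=0$.

Write $\fn_J=(\fn_i)_{i\in J}$ and $\Theta=\#J\log\log Q$, and put $\omega^*(\fn)=\sum_{\fP^l\|\fn}\min(l,2)$. Apply \eqref{eq:mult} to $(3/2)^{\omega^*(\fn_J)}$. It shows that the number of $P\in\mathcal E$ with $\omega^*(\fn_J)>\frac32\Theta$ is
\[
\ll Q^2\exp\big((\tfrac12-\tfrac32\log\tfrac32)\Theta\big)\ll Q^2(\log Q)^{-1/10}.
\]

For the other $P\in\mathcal E$, one of $\fd$ and $\fn_J/\fd$ has at most $\frac34\Theta$ distinct prime factors. Call this ideal $\fa$. It satisfies $Q^{n_i/2}/\cL\ll N\fa_i\ll Q^{n_i/2}\cL$ for all $i\in J$.

If two distinct $P$ of height $O(Q)$ satisfy $\fa\mid\fn(P)$, then all successive minima of $\Lambda_\fa^\circ$ are $O(Q^{1/m})$. So in every case the number of such $P$ is $O(1+Q^2/N\fa)=O(\cL^4Q^2/N\fa)$. In each $k_i$ we have the standard bound $\sum_{N\fb\le Y}(3/4)^{\omega(\fb)}\ll Y(\log Y)^{-1/4}$. Hence the number of these other $P$ is
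\[
\ll Q^2\cL^4\,(4/3)^{3\Theta/4}\sum_\fa\frac{(3/4)^{\omega(\fa)}}{N\fa}\ll Q^2\cL^4(\log\cL)^4\exp\big((\tfrac34\log\tfrac43-\tfrac14)\Theta\big).
\]
Since $\frac14-\frac34\log\frac43>\frac1{30}$, we conclude that $\#\mathcal E\ll Q^2(\log Q)^{-1/75}$. By the Cauchy--Schwarz inequality and \eqref{eq:D2}, the expression \eqref{eq:large} is $O(Q^2(\log Q)^{-1/150+\epsilon})$.
\end{proof}

\section{The asymptotics}\label{sec:asymp}

\subsection{Proof of Proposition \ref{prop:eis}}
Each modulus $[\fd,\ff]$ comes from $O(1)$ ideals $\fd$. If it is not admissible, then the inner sum in \eqref{eq:expanded} is empty. By Propositions \ref{prop:level} and \ref{prop:large}, the sum \eqref{eq:expanded} therefore equals
\[
\frac{Q^2}{\zeta^S(2)}\int\sum_{\fd\text{ small}}\chi(\fd)\varrho([\fd,\ff])W_\fd(\bu)\,d\bu+o(Q^2(\log Q)^r).
\]
Write $\chi(\fd)\varrho([\fd,\ff])$ as the Dirichlet convolution of $\chi(\fd)/N\fd$ with a function $h$. Comparing Euler factors gives
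\[
\sum_\fb|h(\fb)|N\fb^{1/4}<\infty,\qquad\prod_{i\in J}L^{S*}(1,\chi_i)\sum_\fb h(\fb)=\fS(R_\ff).
\]
The terms with $N\fb>\exp(\sqrt{\log Q})$ are thus negligible.

For each remaining $\fb$, the sum over all $\fd$ factors over $i\in J$, and so does the sum over large $\fd$. In the first sum, the $i$-th factor is $L^S(1,\chi_i)+o(1)$ if $\chi_i\ne1$, and it is $(L^{S*}(1,\chi_i)+o(1))\frac{n_i}2\log Q$ if $\chi_i=1$. In the second sum, these factors are $o(1)$ and $O(\log\cL)$ respectively. Hence the integrand is
\[
W(\bu)\Pi(\bu)\big(c_J\fS(R_\ff)+o(1)\big)(\log Q)^r,
\]
uniformly in $\bu$. This proves \eqref{eq:smooth}. \qed

\subsection{The asymptotic formula for $N_\Phi(B)$}
Let $\cG$ be the group of pairs $(\psi,\varphi)$ of Hecke characters of finite order, of $K$ and of $A$, that satisfy \eqref{eq:a} together with
\begin{equation}\label{eq:b}
\varphi|_k=\psi^d|_k,\qquad\text{and}\qquad\psi^\flat=1\ \text{ if }\delta=0 .
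\end{equation}
Here $\varphi|_k=\prod_i\varphi_i|_k$. Let $\cG^*$ be the finite set of pairs in $\cG$ with $\psi\in\Psi$, and put
\[
\mathcal I(\Phi)=\sum_{(\psi,\varphi)\in\cG^*}\int_{V(k_S)}\Phi\cdot\psi_S(\xi)\,\varphi_S(u_1-\theta u_2)^{-1}\,d\nu_S\,d\mu_S .
\]

We apply Proposition \ref{prop:eis} to $W=W_\psi\,\varphi_S(u_1-\theta u_2)^{-1}$, where $\varphi$ satisfies \eqref{eq:a}. If $\delta>0$ we do this for each Eisenstein $\psi\in\Psi$, and if $\delta=0$ we do it for $\psi=\varphi=1$. Expanding $\Pi$, we see that $W\Pi$ is $2^r$ times the sum of $W_\psi\varphi_S^{-1}$ over all solutions $\varphi$ of \eqref{eq:a}. Each term transforms under $k_S^\times$ by the character $\psi^d|_k/\varphi|_k$, which is trivial on $\cO_S^\times\R_{>0}$. Since $\cO_S$ is principal, the average $\natural$ keeps exactly the terms that satisfy \eqref{eq:b}.

If $\delta>0$, then \eqref{eq:poisson} and Proposition \ref{prop:cusp1}, with $Q=B^{1/2}$, give
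\begin{equation}\label{eq:N1}
\lim_{B\to\infty}\frac{N_\Phi(B)}{B(\log B)^r}=\frac{c_J}4\cdot\frac{\zeta^{S*}(1)\,\fS(R)}{L^S(1,\chi)\,\zeta^S(2)}\cdot\mathcal I(\Phi).
\end{equation}
If $\delta=0$, we use Proposition \ref{prop:cusp0}. Partial summation against $H(P)^{-2}$ turns $Q^2(\log Q)^r$ into $2^{-r}(\log B)^{r+1}/(r+1)$. Since $\zeta_K(s)=\zeta(s)L(s,\chi)$, we obtain
\begin{equation}\label{eq:N0}
\lim_{B\to\infty}\frac{N_\Phi(B)}{B(\log B)^{r+1}}=\frac{c_J}{4(r+1)}\cdot\frac{\zeta^{S*}(1)^2\,\fS(g_0)}{\zeta^S(2)^2}\cdot\mathcal I(\Phi).
\end{equation}

\section{Analysis of the leading constant}\label{sec:const}

We now interpret the three factors on the right of \eqref{eq:N1} and \eqref{eq:N0}. Put $\iota=1$ if every $i\in I$ is split, and $\iota=2$ otherwise.

\subsection{The Brauer group}
We identify Hecke characters of finite order with elements of $H^1(\,\cdot\,,\Q/\Z)$. In the affine coordinates $t=u_2=1$, define
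\[
\cB(\psi,\varphi)=\Cor_{K/k}(\psi,\xi)-\sum_{i\in I}\Cor_{k_i/k}(\varphi_i,z-\theta_i)\in\Br k(X).
\]
Let $\cG_0\subset\cG$ consist of the pairs $(\phi\circ N_{K/k},\phi\circ N_{A/k})$, where $\phi$ is a character of $k$ of finite order. The standard facts about residues used below can be found in \cite{CS}.

\begin{lemma}\label{lem:brauer}
The map $\cB$ induces an isomorphism $\cG/\cG_0\to\Br U/\Br k$.
\end{lemma}

\begin{proof}
Let $(\psi,\varphi)$ be any pair of characters of finite order. By \eqref{eq:div}, the only possible residues of $\cB(\psi,\varphi)$ are the following.
\begin{itemize}
\item Along $D$, the residue is $\psi^\flat$.
\item Along the fibre at infinity, it is $\varphi|_k/\psi^d|_k$.
\item Along the component belonging to a factor $M$ of $K_i$, it is $(\psi\circ N_{M/K})/(\varphi_i\circ N_{M/k_i})$.
\end{itemize}
By purity, $\cB(\psi,\varphi)$ lies in $\Br U$ exactly when $(\psi,\varphi)\in\cG$.

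Let $\cB_1\in\Br U$. If $\delta>0$, then $U$ is the complement of the smooth curve $D\cong\bP^1_K$ in the surface $X'$ from the proof of Lemma \ref{lem:cone}. So the residue of $\cB_1$ along $D$ lies in $H^1(\bP_K^1,\Q/\Z)=H^1(K,\Q/\Z)$. Its corestriction to $k$ vanishes, by reciprocity on the generic fibre of $\pi$. By Lemma \ref{lem:tate}, the residue equals $\psi^\flat$ for some $\psi$. If $\delta=0$, take $\psi=1$.

In both cases $\cB_1-\Cor(\psi,\xi)$ is unramified on the generic fibre. That fibre is a conic, so this class comes from an element of $\Br k(z)$. The element is unramified at the points of $\A^1$ where $f\ne0$, since the fibres there are geometrically integral. By Faddeev's exact sequence, it equals a constant minus $\sum\Cor(\varphi_i,z-\theta_i)$ for some $\varphi$. This proves surjectivity.

Since $\xi\bar\xi$ is a constant multiple of $N_{A/k}(z-\theta)$, the pairs in $\cG_0$ give constant classes. Conversely, suppose that $\cB(\psi,\varphi)$ is constant. Then $\psi^\flat=1$, so modulo $\cG_0$ we may assume that $\psi=1$. The kernel of $\Br k(z)\to\Br k(X)$ is generated by $(\chi,f)$. Taking residues on $\A^1$, we find that $\varphi=1$ or $\varphi=\chi\circ N_{A/k}$. Both pairs lie in $\cG_0$.
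\end{proof}

The map $\cG^*\to\cG/\cG_0$ is onto and $\iota$-to-one, because $\phi\circ N_{K/k}$ determines $\phi$ up to $\chi$. In particular, $\Br U/\Br k$ is finite. On $V(k_v)$, local class field theory gives
\[
\exp\big(2\pi\mathrm i\,\inv_v\cB(\psi,\varphi)\big)=\psi_v(\xi)\,\varphi_v(u_1-\theta u_2)^{-1}.
\]
For $(\psi,\varphi)\in\cG^*$ and $v\notin S$, this equals $1$ on $U(\cO_v)$, by \eqref{eq:a} and the list of orbits in \S\ref{ss:local}. So $\mathcal U_S^{\Br U}=\mathcal W\times\prod_{v\notin S}U(\cO_v)$ for some $\mathcal W\subset U(k_S)$. Orthogonality of characters now gives
\begin{equation}\label{eq:I}
\mathcal I(\Phi)=\iota\,\beta(U)\int_{\mathcal W}\Phi\,d\nu_S\,d\mu_S .
\end{equation}

\begin{example}\label{ex:Br}
Let $f$ be a product of two irreducible quadratics with $k_1=k_2\ne K$, and let $L=D+\cF$. Let $\chi'$ be the character of $k_1/k$. An Eisenstein character has $\psi^\flat=1$ or $\psi^\flat=\chi'\circ N_{K/k}$. In the second case \eqref{eq:a} gives $\Ind_K^k\psi\cong\Ind_{k_i}^k\varphi_i$, and taking determinants gives $\varphi_i|_k=\chi\chi'\psi|_k$. So in both cases all four solutions of \eqref{eq:a} satisfy \eqref{eq:b}. Hence $\Br U/\Br k$ has order $4$, whereas $\Br X/\Br k$ has order $2$. The two extra classes come from a dihedral cusp form.
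\end{example}

\subsection{The Euler product}
As a Galois representation, $\Pic X_{\bar k}\otimes\Q$ is $\Q^2\oplus\bigoplus_{i\in I}\Ind_{k_i}^k\chi_i$. The geometric components of $C_i$ span a copy of $\Ind_{k_i}^k1$, and those of $D$ span $1\oplus\chi$. The geometric components of $E$ are linearly independent. Hence
\[
L(s,\Pic U_{\bar k})=\prod_{i\in J}L(s,\chi_i)\times\begin{cases}\zeta(s)/L(s,\chi),&\delta>0,\\ \zeta(s)^2,&\delta=0.\end{cases}
\]
Let $v\notin S$, and form $Z_v$ with $\psi=1$. By \eqref{eq:measure} and the calculations of \S\ref{sec:cusp},
\[
\tau_{L,v}(U(\cO_v))=\frac{1+q_v^{-1}}{L_v(1,\chi)}\,\EE_v[Z_v(1)]=\begin{cases}(1+q_v^{-1})L_v(1,\chi)^{-1}\,\EE_v[R_v],&\delta>0,\\ (1+q_v^{-1})^2\,\EE_v[g_{0,v}],&\delta=0.\end{cases}
\]
It follows that the middle factor in each of \eqref{eq:N1} and \eqref{eq:N0} equals
\begin{equation}\label{eq:euler}
L^{S*}(1,\Pic U_{\bar k})\prod_{v\notin S}L_v(1,\Pic U_{\bar k})^{-1}\tau_{L,v}(U(\cO_v)).
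\end{equation}

\subsection{The effective cone constant}
All units on $U_{\bar k}$ are constant, so $\Pic U$ embeds in $\Pic U_{\bar k}$. The latter group is $\Pic X'_{\bar k}$ if $\delta=0$, and it is the quotient of $\Pic X'_{\bar k}$ by $D^+$ and $D^-$ if $\delta>0$. In the second case $D^\pm$ span a direct summand, since the two components of an active fibre are dual to them. So $\Pic U$ is torsion-free.

Consider the subgroup of $\Pic U$ generated by $D$ and the vertical curves. It has a basis consisting of $\cF$ and the $C_i$ with $i\in J_s$, together with $D$ if $\delta=0$. Its index is $2$ if the generic fibre of $\pi$ has a rational point, and $1$ otherwise.

Such a point exists exactly when $(\chi,f)=0$ in $\Br k(z)$. This requires every $i$ to be split. Conversely, if every $i$ is split, then $(\chi,f)$ is constant, and it vanishes because $X(\A_k)\ne\emptyset$. So the index is $2/\iota$.

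In the dual coordinates, $\Eff(U)^\vee$ is given by $y_\cF\ge0$ and $0\le y_i\le n_iy_\cF$, together with $y_D\ge0$ if $\delta=0$. Since $-K_X=D+2\cF$, we obtain
\[
\alpha(U)=\frac\iota2\int_0^\infty e^{-2y}\prod_{i\in J_s}(n_iy)\,dy=\frac{\iota\,r!\,c_J}4 .
\]
Thus the first factor in each of \eqref{eq:N1} and \eqref{eq:N0} equals $\alpha(U)/(\iota\,(b-1)!)$. Multiplying by \eqref{eq:euler} and \eqref{eq:I}, and using \eqref{eq:measure} at the places of $S$, we obtain Proposition \ref{prop:equi}. Theorem \ref{thm:main} is now proved. \qed

\end{document}
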